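# Realisation of exact functors by DG bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Orlov's representability theorem requires neither properness nor smoothness. Every fully faithful exact functor out of the perfect complexes, or the bounded derived category of coherent sheaves, on a reduced noetherian scheme is induced by an essentially unique DG bimodule. The same holds for semiprime noetherian rings, which answers a question of Rickard for these rings. Reducedness cannot be dropped: the affine double line has derived autoequivalences that are not of Fourier–Mukai type. We give a necessary and sufficient condition for the existence of such autoequivalences for all orders over noetherian domains of positive dimension. For a Gorenstein affine scheme of pure dimension $d\ge1$ over a field, all derived autoequivalences are of Fourier–Mukai type exactly when the scheme is reduced, or $d\geq 2$ and the field is uncountable.

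## 1. Introduction

Fix a ground field $k$; most of the article allows any commutative ring. We study which exact functors between derived categories come from differential graded (DG) bimodules.

### 1.1. Realisation theorems for schemes and rings

The model for our results is Orlov's representability theorem.

**Theorem 1.1** ([Orl97]). *Let $X$ and $Y$ be smooth projective varieties. Every fully faithful exact functor $D^b(\operatorname{coh}X)\to D^b(\operatorname{coh}Y)$ is isomorphic to a Fourier–Mukai functor*
$$\Phi_E=\mathbf Rp_{Y*}(E\otimes^{\mathbf L}p_X^*-),$$
*and the kernel $E$ is unique up to isomorphism.*

This theorem has been extended to smooth stacks with projective coarse space [Kaw04], to projective schemes without zero-dimensional associated points [LO10], to complexes with suitable projective support [CS14], and to smooth proper varieties [Ola20]. These proofs write a sheaf $A$ as a quotient of a sheaf $P$ with $\operatorname{Hom}(A,P)=0$. That is impossible for the structure sheaf of an affine scheme. Without properness, DG enhancements are known to be unique [LO10, CNS22], but this does not say that a *given* equivalence lifts to them; see [CS17, CNS26] for this circle of questions. We know of no earlier proof of Orlov's theorem even for the affine plane.

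Recall that a *quasi-functor* between DG categories is a DG bimodule that is representable, up to quasi-isomorphism, on one side. Let $\mathcal P$ be a triangulated subcategory of a bounded derived category, with its standard enhancement, and let $\mathcal C$ be a pretriangulated DG category. An exact functor $\mathcal P\to H^0(\mathcal C)$ is *realisable* if it is isomorphic, as an exact functor, to one induced by a quasi-functor.

We say that $\mathcal P$ has the *realisation property* if every fully faithful exact functor from $\mathcal P$ to any $H^0(\mathcal C)$ is realised by a quasi-functor that is unique up to isomorphism. In particular, $\mathcal P$ then has a strongly unique enhancement in the sense of [LO10].

**Theorem 1.2** (Theorem 4.2). *If $X$ is a reduced noetherian scheme, then $\operatorname{Perf}X$ and $D^b(\operatorname{coh}X)$ have the realisation property.*

**Corollary 1.3** (Corollary 4.3). *Let $X$ and $Y$ be separated $k$-schemes of finite type, with $X$ reduced. Every fully faithful exact functor $\operatorname{Perf}X\to D_{qc}(Y)$ is a Fourier–Mukai functor with a unique kernel. So is every exact equivalence $D^b(\operatorname{coh}X)\to D^b(\operatorname{coh}Y)$.*

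Rickard [Ric91] asked whether every derived equivalence between algebras is given by a complex of bimodules. Positive answers are known, for instance, for finite-dimensional hereditary algebras [MY01] and for the dual numbers [AM15, CY18]. The next result covers Weyl algebras, enveloping algebras of finite-dimensional Lie algebras and, for $k=\mathbb Z$, integral group rings of finite groups.

**Theorem 1.4** (Theorem 4.4). *If $\Lambda$ is a semiprime right noetherian algebra, then $\operatorname{per}\Lambda$ and $D^b(\operatorname{mod}\Lambda)$ have the realisation property.*

### 1.2. Non-realisable equivalences

Let $S$ be a commutative noetherian domain that is not a field, with field of fractions $K$, and put
$$\widehat S=\varprojlim_{f\neq0}S/fS.$$
By an *$S$-order* we mean an $S$-algebra $\Lambda$ that is finitely generated and torsion-free as an $S$-module. The algebra $\Lambda_K=\Lambda\otimes_SK$ need not be semisimple.

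A *central ghost* of $\Lambda_K$ is a natural endomorphism of the identity of $D^b(\operatorname{mod}\Lambda_K)$ that commutes with the shift and vanishes on modules.

**Theorem 1.5** (Theorem 5.2). *For an $S$-order $\Lambda$, the following are equivalent:*

1. *$D^b(\operatorname{mod}\Lambda)$ has the realisation property.*
2. *$\operatorname{per}\Lambda$ has the realisation property.*
3. *Every $S$-linear exact autoequivalence of $\operatorname{per}\Lambda$ is realisable.*
4. *Either $S=\widehat S$, or $\Lambda_K$ has no non-zero central ghost.*

For example, $\mathbb Z[\varepsilon]/(\varepsilon^2)$ has non-realisable derived autoequivalences, whereas no order over a complete local domain has any. In geometry the criterion becomes explicit.

**Theorem 1.6** (Theorem 5.6). *Let $X$ be a Gorenstein affine $k$-scheme of finite type and pure dimension $d\ge1$. Every exact autoequivalence of $\operatorname{Perf}X$ is a Fourier–Mukai functor if and only if $X$ is reduced, or $d\geq2$ and $k$ is uncountable. The same holds for $D^b(\operatorname{coh}X)$.*

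Thus Orlov's theorem fails for the affine double line over every field. For the affine double plane it fails over $\overline{\mathbb Q}$ and holds over $\mathbb C$. Exact functors that are not of Fourier–Mukai type were known before [RVN19, CO26], but we know of no earlier example that is an equivalence between derived categories of schemes.

### 1.3. Extension of natural isomorphisms

An exact functor $F$ determines a graded bimodule $\operatorname{Hom}^*(-,F-)$, and realising $F$ amounts to endowing this bimodule with an $A_\infty$-structure. Jasso and Muro [JM25a] developed an obstruction theory for such structures, governed by the self-extensions of the graded bimodule. For an entire derived category these groups are hard to compute. Over the heart, on the other hand, the problem is unobstructed for degree reasons. Everything therefore depends on extending a natural isomorphism from the heart to all complexes.

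We follow Orlov's induction on the length of a complex, but divide each step in two. His argument applies when the top cohomology is torsion. An arbitrary complex is reduced to that case by coning off a torsion-free object. In the reduced case this object can be chosen so that the resulting morphism of triangles is unique. For general orders one obtains only a convergent family of approximations.

Our counterexamples arise when the limit is not defined over $S$. They are built from natural automorphisms of the identity that do not lift to the enhancement. Automorphisms of this kind also underlie the non-liftable Calabi–Yau structures of [JM25b].

We make no claims about unbounded derived categories or about non-semisimple finite-dimensional algebras.

**Structure of the article.** Section 2 reduces realisation to an extension problem, which is solved in Section 3. Section 4 proves the results of §1.1, and Section 5 proves those of §1.2.

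**Conventions.** From now on $k$ is a commutative ring, and all rings, schemes, categories and functors are over $k$. Abelian categories are essentially small, and modules are right modules. We use cohomological grading, and $D^{\le n}$, $D^{\geq n}$ refer to the standard t-structure.

## 2. DG enhancements and quasi-functors

This section contains two reductions. Both are variants of known arguments.

### 2.1. Realisation on the heart

We identify isomorphism classes of quasi-functors with morphisms in the homotopy category of DG categories [Toë07]. The standard enhancement of $D^b(\mathcal A)$ is the DG quotient of the pretriangulated hull of $\mathcal A$ by the acyclic complexes. By the universal property of DG quotients [Dri04], a quasi-functor on it is determined by its restriction to $\mathcal A$. A quasi-functor on $\mathcal A$ extends to it precisely when it kills the short exact sequences, viewed as three-term complexes.

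**Lemma 2.1.** *Let $\mathcal B$ be a linear category and $F\colon\mathcal B\to H^0(\mathcal C)$ a functor such that $\operatorname{Hom}(FA,FB[i])=0$ for all $A,B$ and $i<0$. Then $F$ is induced by a quasi-functor, unique up to isomorphism.*

*Proof.* Let $\mathcal C'\subset\mathcal C$ be the full DG subcategory on the essential image of $F$. Since $\mathcal B$ has a cofibrant model in non-positive degrees, the map $\tau_{\le0}\mathcal C'\to\mathcal C'$ induces a bijection on homotopy classes of morphisms from $\mathcal B$. By hypothesis, $\tau_{\le 0}\mathcal C'\to H^0(\mathcal C')$ is a quasi-equivalence. Finally, homotopy classes of morphisms between linear categories are isomorphism classes of functors. ∎

**Definition 2.2.** An abelian category $\mathcal A$ has the *extension property* if, for every exact endofunctor $G$ of $D^b(\mathcal A)$, every natural isomorphism $\mathrm{id}|_{\mathcal A}\to G|_{\mathcal A}$ extends to an isomorphism of exact functors $\mathrm{id}\to G$.

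This is essentially the notion of a D-standard category of [CY18]. The next proof uses the realisation functor of [BBD82] in its DG form.

**Proposition 2.3.** *If $\mathcal A$ has the extension property, then $D^b(\mathcal A)$ has the realisation property.*

*Proof.* Let $F\colon D^b(\mathcal A)\to H^0(\mathcal C)$ be fully faithful and exact. After shrinking $\mathcal C$, we may assume that it is an equivalence. Lemma 2.1 lifts $F|_{\mathcal A}$ uniquely to a quasi-functor.

This quasi-functor sends a short exact sequence $A\to B\to C$ to the cone of a morphism $\operatorname{cone}(FA\to FB)\to FC$ that extends $FB\to FC$. There is only one such morphism, since $\operatorname{Hom}(FA[1],FC)=0$. It is invertible because $F$ is exact.

Hence there is a unique quasi-functor $\Phi$ on $D^b(\mathcal A)$ that agrees with $F$ on $\mathcal A$. The extension property, applied to $F^{-1}H^0(\Phi)$, gives $F\cong H^0(\Phi)$. ∎

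### 2.2. Perfect complexes

Put $D=D^b(\mathcal A)$. A triangulated subcategory $\mathcal P\subset D$ is *approximating* if the following hold:

- Every $M\in D$ has, for every $c$, a *$c$-approximation*: a morphism $P\to M$ with $P\in\mathcal P$ and cone in $D^{\le -c}$.
- For every $P\in\mathcal P$, we have $\operatorname{Hom}(P,D^{\le-c})=0$ for $c\gg0$.

Perfect complexes are approximating over a right noetherian ring, by truncation of projective resolutions. They are also approximating over a noetherian scheme, where the first condition is [LN07, Theorem 4.1].

The next proof is an instance of the completion technique of [Kra20, Nee18].

**Proposition 2.4.** *If $D$ has the realisation property, then so does every approximating subcategory $\mathcal P$.*

*Proof.* Let $F\colon\mathcal P\to H^0(\mathcal C)$ be an exact equivalence. The objects $FP$ are compact generators of the derived category $D(\mathcal C)$. For $M\in D$ and $N\in D(\mathcal C)$, define functors on $\mathcal P$ by
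$$hM=\operatorname{Hom}(-,M),\qquad hN=\operatorname{Hom}(F-,N).$$

Each $c$-approximation $P_0\to M$ starts a sequence $P_0\to P_1\to\cdots$ over $M$ in which $P_i\to M$ is a $(c+i)$-approximation. The object $N=\operatorname{hocolim}FP_i$ satisfies $hN\cong\varinjlim hP_i\cong hM$.

The cones of the maps $P_i\to P_{i+1}$ lie in $D^{\le-c}$. Hence, whenever $hN'$ vanishes on $\mathcal P\cap D^{\le1-c}$, the Milnor sequence gives
$$\operatorname{Hom}(N,N')\cong\operatorname{Nat}(hN,hN')\cong\operatorname{Hom}(FP_0,N').\tag{2.1}$$
Similarly, $\operatorname{Hom}(M,M')\cong\operatorname{Nat}(hM,hM')$ for $M'\in D^{\ge2-c}$. We may increase $c$ at will by dropping initial terms. Thus $M\mapsto N$ defines a fully faithful functor $\widehat F\colon D\to D(\mathcal C)$, characterised by $h\widehat F\cong h$. It extends $F$ and commutes with the shift.

To see that $\widehat F$ is exact, take an exact triangle $M\to M'\to M''\to M[1]$, and let $N'$ be a cone of $\widehat FM\to\widehat FM'$. For $c\gg0$, both $hN'$ and $h(M[1])$ vanish on $\mathcal P\cap D^{\le1-c}$. Choose an exact triangle $P\to P'\to P''\to P[1]$ in $\mathcal P$ that maps to the given one by $c$-approximations. For this, choose first $P$, then a sufficiently accurate $P'$, and take the cone.

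Axiom TR3 gives a morphism $FP''\to N'$, which by (2.1) extends to $t\colon\widehat FM''\to N'$. By (2.1) again, $t$ is compatible with the maps from $\widehat FM'$ and to $\widehat FM[1]$. The five lemma shows that $ht$ is invertible, and hence so is $t$.

Therefore $\widehat F$ is realisable, and so is its restriction $F$.

For uniqueness, let $\Phi$ realise $F$. Composing the restricted DG Yoneda functor with the equivalence of derived categories induced by $\Phi$ gives an extension $\widehat\Phi$ of $\Phi$ to $D$ with $hH^0(\widehat\Phi)\cong h$. Thus $H^0(\widehat\Phi)\cong\widehat F$. Lemma 2.1 determines $\widehat\Phi$ on $\mathcal A$, and hence everywhere. ∎

## 3. Extension of natural isomorphisms

Throughout this section $\mathcal A$ is an abelian category with a Serre subcategory $\mathcal T$, whose objects we call *torsion*. An object $P$ is *torsion-free* if $\operatorname{Hom}(\mathcal T,P)=0$. We assume that **every object of $\mathcal A$ is a quotient of a torsion-free object**.

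Fix an exact endofunctor $G$ of $D=D^b(\mathcal A)$ and a natural isomorphism $\iota\colon\mathrm{id}|_{\mathcal A}\to G|_{\mathcal A}$. Shifting gives isomorphisms $\iota\colon A[i]\to G(A[i])$ for $A\in\mathcal A$. In particular $G$ is t-exact and $H^nG\cong H^n$.

### 3.1. Morphisms with coefficients

Suppose that $\mathcal A$ is linear over a commutative ring $S$, and let $R$ be a flat commutative $S$-algebra. We do not assume that $G$ is $S$-linear. Section 4 uses only the case $R=S=k$.

An *$R$-morphism* $X\to Y$ is an element of $\operatorname{Hom}(X,Y)\otimes_SR$. By flatness, exact triangles induce long exact sequences of $R$-morphisms.

Axiom TR3 also holds for $R$-morphisms. Indeed, for two given exact triangles it asserts that an $S$-linear map, from morphisms of triangles to commutative squares, is surjective. Both modules are kernels of maps between finite sums of Hom modules, so their formation commutes with $-\otimes_SR$.

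**Definition 3.1.** An *extension* on a full subcategory $\mathcal E\subset D$ is a family of $R$-morphisms $\eta_X\colon X\to GX$, for $X\in\mathcal E$, such that:

- $Gu\circ\eta_X=\eta_Y\circ u$ for every ordinary morphism $u\colon X\to Y$ in $\mathcal E$;
- $\eta=\iota$ on the shifts of torsion-free objects that belong to $\mathcal E$.

Let $D_n=D^{\geq0}\cap D^{\le n}$, and let $D_n'\subset D_n$ consist of the complexes whose $H^n$ is torsion. Thus $D_{n-1}\subset D'_n\subset D_n$.

**Lemma 3.2.** *Suppose that, for all $n\ge1$, every extension on $D_{n-1}$ prolongs uniquely to $D_n$. Then there is a unique extension $\eta$ on $D$. It commutes with the shift and restricts to $\iota$ on $\mathcal A$. If $R=S$, it is an isomorphism of exact functors.*

*Proof.* The only extension on $D_0$ is $\iota$, since every object is a quotient of a torsion-free one. By induction there is a unique extension on $D^{\ge0}$, and by shifting there is a unique one on each $D^{\geq m}$. These glue. The conjugate of $\eta$ by the shift is again an extension, so it equals $\eta$. The last claim follows from the five lemma. ∎

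Fix $n\ge1$. For each morphism $\pi\colon P[-n]\to X$ with $P$ torsion-free, choose an exact triangle
$$P[-n]\xrightarrow{\ \pi\ }X\xrightarrow{\ v_\pi\ }X_\pi\longrightarrow P[1-n].$$
Let $\eta$ be an extension on a subcategory $\mathcal E\supset D_{n-1}$ that contains $X_\pi$. It is natural with respect to $X_\pi\to P[1-n]$. Hence TR3 yields an $R$-morphism $e_\pi\colon X\to GX$ such that
$$Gv_\pi\circ e_\pi=\eta_{X_\pi}\circ v_\pi,\tag{3.1}$$
$$e_\pi\circ\pi=G\pi\circ\iota.\tag{3.2}$$
A morphism that kills $\pi$ factors through $v_\pi$. Therefore (3.1) implies
$$Gv\circ e_\pi=\eta_Y\circ v\qquad\text{whenever }v\colon X\to Y,\ \ Y\in\mathcal E,\ \ v\pi=0.\tag{3.3}$$

**Lemma 3.3.** *Let $D_{n-1}\subset\mathcal E\subset\mathcal E'$ be full additive subcategories, and let $\eta$ be an extension on $\mathcal E$. Suppose given, for each $X\in\mathcal E'$, a class of "admissible" morphisms $\pi\colon P[-n]\to X$ with $P$ torsion-free and $X_\pi\in\mathcal E$. Assume the following:*

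*(a) Every morphism from $X\in\mathcal E'$ to an object of $\mathcal E$ kills some admissible $\pi$.*

*(b) If $\pi$ is admissible for $X$ and $\pi'$ for $X'$, then every $R$-morphism $\theta\colon X'\to GX$ with $Gv_\pi\circ\theta=0$ and $\theta\circ\pi'=0$ vanishes.*

*Then $e_\pi$ depends only on $X$, and these $R$-morphisms form a natural prolongation of $\eta$ to $\mathcal E'$.*

*Proof.* Let $u\colon X'\to X$ be a morphism in $\mathcal E'$, and let $\pi$ and $\pi'$ be admissible with $v_\pi u\pi'=0$. Put
$$\theta=e_\pi\circ u-Gu\circ e_{\pi'}.$$
By (3.1) for $\pi$ and (3.3) for $\pi'$, we have $Gv_\pi\circ\theta=0$. Moreover $u\pi'=\pi s$ for some $s\colon P'[-n]\to P[-n]$. So (3.2) and the naturality of $\iota$ give $\theta\pi'=0$. By (b),
$$e_\pi\circ u=Gu\circ e_{\pi'}.\tag{3.4}$$

Given two choices $e_{\pi_1}$ and $e_{\pi_2}$ for $X$, use (a) to find an admissible $\pi'$ killed by both $v_{\pi_1}$ and $v_{\pi_2}$. Equation (3.4) with $u=\mathrm{id}$ gives $e_{\pi_1}=e_{\pi'}=e_{\pi_2}$.

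Naturality now follows from (a) and (3.4). For $X\in\mathcal E$, apply (a) and (3.3) to $v=\mathrm{id}_X$ to get $e_\pi=\eta_X$. ∎

### 3.2. Complexes with torsion top cohomology

A *cover* of $X\in D^{\le n}$ is a morphism $\pi\colon P[-n]\to X$ with $P$ torsion-free and $H^n\pi$ an epimorphism. Covers exist: represent $X$ by a complex that vanishes above degree $n$, and map a torsion-free object onto its last term.

**Proposition 3.4.** *Every extension $\eta$ on $D_{n-1}$ prolongs uniquely to $D_n'$. The prolongation satisfies $\eta_X\circ\rho=G\rho\circ\iota$ for every $\rho\colon Q[-n]\to X$ with $Q$ torsion-free.*

*Proof.* Apply Lemma 3.3 with the covers as admissible morphisms. Their cones lie in $D_{n-1}$.

For (a), let $Z$ be the fibre of a morphism $X\to Y$ with $Y\in D_{n-1}$. Then $Z\in D^{\le n}$, and $H^nZ\to H^nX$ is an epimorphism. A cover of $Z$ therefore gives the required cover of $X$.

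For (b), the equation $Gv_\pi\circ\theta=0$ alone suffices, because
$$\operatorname{Hom}(X',G(P[-n]))\cong\operatorname{Hom}(H^nX',P)=0$$
for $X'\in D_n'$. This also proves uniqueness.

The last claim is (3.2) for a cover of the form $(\rho,\pi)\colon(Q\oplus P)[-n]\to X$. ∎

### 3.3. Generically semisimple categories

**Proposition 3.5.** *Suppose that $R=S$ and that every short exact sequence in $\mathcal A/\mathcal T$ splits. Then every extension on $D'_n$ prolongs uniquely to $D_n$.*

*Proof.* For $X\in D_n$, call $\pi\colon P[-n]\to X$ admissible if $P$ is torsion-free and $H^n\pi$ is a monomorphism with torsion cokernel. Then $X_\pi\in D'_n$. We check the hypotheses of Lemma 3.3.

For (a), let $Z$ be the fibre of $v\colon X\to Y$, where $Y\in D_n'$. The cokernel of $H^nZ\to H^nX$ is torsion. A cover of $\tau_{\le n}Z$ thus gives a morphism $\pi_0\colon P_0[-n]\to X$, killed by $v$, such that $H^n\pi_0$ is an epimorphism in $\mathcal A/\mathcal T$.

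This epimorphism splits. Hence there is a subobject $P\subset P_0$ in $\mathcal A$ on which it becomes an isomorphism in $\mathcal A/\mathcal T$. The kernel of $P\to H^nX$ is both torsion and torsion-free, so it vanishes. The restriction of $\pi_0$ to $P[-n]$ is therefore admissible.

For (b), write $\theta=G\pi\circ g$ with $g\colon X'\to G(P[-n])$. The morphism $H^n(G\pi)\cong H^n\pi$ is a monomorphism, so $\theta\pi'=0$ gives $H^ng\circ H^n\pi'=0$. Thus $H^ng$ factors through the torsion object $\operatorname{coker}H^n\pi'$. Its target is torsion-free, so $H^ng=0$. Since $X'\in D^{\le n}$, it follows that $g=0$.

The identity of $P[-n]$ is admissible, so the prolongation equals $\iota$ on this object. Finally, every extension on $D_n$ satisfies (3.1) and (3.2), and these determine it by (b). ∎

### 3.4. Orders

Let $S$, $K$ and $\widehat S$ be as in §1.2, and put $V=\widehat S/S$. The following facts go back to Matlis [Mat64].

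**Lemma 3.6.** *The map $S\to\widehat S$ is injective, and $V$ is a $K$-vector space. In particular, $\widehat S$ is faithfully flat over $S$. For a finitely generated $S$-module $J$, the module $\widehat J=J\otimes_S\widehat S$ is separated and complete with respect to the submodules $f\widehat J$, $f\ne0$.*

*Proof.* Injectivity follows from Krull's intersection theorem. Taking the limit over $g$ of the sequences $0\to S/g\to S/fg\to S/f\to0$ gives an exact sequence
$$0\to\widehat S\xrightarrow{f}\widehat S\to S/f\to0.$$
By the snake lemma, $f$ acts bijectively on $V$.

Let $L\subset J$ be a free submodule with torsion quotient. It is open in $J$ and carries the induced topology. Hence $\varprojlim J/fJ$ is an extension of $J/L$ by $\widehat L$. So is $\widehat J$, and the comparison map is bijective. As $\widehat J/f\widehat J=J/fJ$, the last claim follows. ∎

Let $\Lambda$ be an $S$-order. Take $\mathcal A=\operatorname{mod}\Lambda$, let $\mathcal T$ consist of the $S$-torsion modules, and let $R=\widehat S$. The Hom modules of $D$ are finitely generated over $S$.

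**Proposition 3.7.** *In this situation:*

1. *There is a unique extension on $D$. It commutes with the shift and restricts to $\iota$ on $\mathcal A$.*
2. *Let $\theta_X\colon X\to GX$, for $X\in\operatorname{per}\Lambda$, be a natural family of $\widehat S$-morphisms. If $\theta$ vanishes on all $\Lambda[i]$, then $\theta=0$.*

*Proof.* (1) By Lemma 3.2 and Proposition 3.4, it suffices to prolong an extension $\eta$ uniquely from $D'_n$ to $D_n$.

Fix $X\in D_n$ and a cover $\pi\colon P[-n]\to X$ with $P$ free. For $0\ne f\in S$, write $v_f\colon X\to X_f$ for $v_{f\pi}$. Then $X_f\in D_n'$.

Every morphism $v\colon X\to Y$ with $Y\in D'_n$ kills some $f\pi$, because $\operatorname{Hom}(P[-n],Y)=\operatorname{Hom}(P,H^nY)$ is torsion.

For $X'\in D$, let $J(X')\subset\operatorname{Hom}(X',GX)$ consist of the morphisms that factor through $G\pi$. The naturality of $\iota$ gives $G(f\pi)=f\,G\pi$. Hence the $\widehat S$-morphisms $X'\to GX$ killed by $Gv_f$ form the submodule $f\widehat{J(X')}$. By separatedness,
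$$Gv_f\circ\theta=0\ \text{ for all }f\quad\Longrightarrow\quad\theta=0.\tag{3.5}$$

The solutions of (3.1) for $f\pi$ form a non-empty coset $E_f$ of $f\widehat{J(X)}$. By (3.3), we have $E_{fg}\subset E_f$. By completeness, these cosets have exactly one common element, which we call $\eta_X$. This is the only possible value of a prolongation.

By (3.3), we have $Gv\circ\eta_X=\eta_Y\circ v$ for all $v\colon X\to Y$ with $Y\in D_n'$. In particular, $\eta_X$ has its old value when $X\in D'_n$.

For $u\colon X'\to X$ in $D_n$, both $\eta_X\circ u$ and $Gu\circ\eta_{X'}$ become $\eta_{X_f}v_fu$ after composition with $Gv_f$. They agree by (3.5).

Finally, let $X=Q[-n]$ with $Q$ torsion-free. The last claim of Proposition 3.4 shows that $\iota\in E_f$ for all $f$, so $\eta_X=\iota$.

(2) We use free covers $\pi$, so that $X_\pi$ and $X_f$ are perfect when $X$ is. Argue by induction on the length of the interval containing the cohomology of $X$.

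If $X$ is a shifted module, then $\theta_X\pi=0$ forces $\theta_X=0$. In the inductive step, suppose first that the top cohomology is torsion. Then $Gv_\pi\circ\theta_X=\theta_{X_\pi}v_\pi=0$, and $\theta_X=0$ as in Proposition 3.4. The general case follows by applying this to the $X_f$ and using (3.5). ∎

## 4. Realisation theorems

We first combine the two preceding sections, and then specialise.

**Theorem 4.1.** *Let $\mathcal T$ be a Serre subcategory of an abelian category $\mathcal A$. Suppose that every object of $\mathcal A$ is a quotient of a torsion-free object, and that every short exact sequence in $\mathcal A/\mathcal T$ splits. Then $D^b(\mathcal A)$ and all its approximating subcategories have the realisation property.*

*Proof.* Lemma 3.2 and Propositions 3.4 and 3.5, with $R=S=k$, give the extension property. Apply Propositions 2.3 and 2.4. ∎

### 4.1. Schemes

**Theorem 4.2.** *If $X$ is a reduced noetherian scheme, then $\operatorname{Perf}X$ and $D^b(\operatorname{coh}X)$ have the realisation property.*

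*Proof.* Let $\mathcal T\subset\operatorname{coh}X$ consist of the sheaves that vanish at all generic points. The quotient category is the product of the categories of finite-dimensional vector spaces over the residue fields of these points.

Since $X$ is reduced, its ideal sheaves are torsion-free. A section of a coherent sheaf $A$ over an open set extends to a morphism $I^m\to A$ for $m\gg0$, where $I$ is an ideal defining the complement. Hence $A$ is a quotient of a finite sum of ideal sheaves, and Theorem 4.1 applies. ∎

**Corollary 4.3.** *Let $X$ and $Y$ be separated schemes of finite type over a field $k$, with $X$ reduced. Let $F$ be a fully faithful exact functor $\operatorname{Perf}X\to D_{qc}(Y)$, or an exact equivalence $D^b(\operatorname{coh}X)\to D^b(\operatorname{coh}Y)$. Then $F\cong\Phi_E$ for an object $E\in D_{qc}(X\times Y)$, unique up to isomorphism.*

*Proof.* The assignment $E\mapsto\Phi_E$ identifies kernels with coproduct-preserving quasi-functors $D_{qc}(X)\to D_{qc}(Y)$. Restriction identifies these with quasi-functors $\operatorname{Perf}X\to D_{qc}(Y)$ [Toë07, Theorems 7.2 and 8.9; BFN10, Theorem 1.2]. The first case therefore follows from Theorem 4.2.

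In the second case, realise $F$ by a quasi-functor $\Phi$, and let $E$ be the kernel of $\Phi|_{\operatorname{Perf}X}$. Since $\Phi_E$ is the left Kan extension of this restriction, there is a comparison morphism $\Phi_EM\to FM$ for $M\in D^b(\operatorname{coh}X)$.

The perfect complexes are the objects $Q$ such that, for each $M$, one has $\operatorname{Hom}(Q,M[i])=0$ for $i\gg0$. Hence $F$ restricts to an equivalence $\operatorname{Perf}X\to\operatorname{Perf}Y$, and so $\Phi_E$ is an equivalence. For perfect $Q$, the functor $\operatorname{Hom}(FQ,-)$ takes the comparison morphism to the identity of $\operatorname{Hom}(Q,M)$. The objects $FQ$ generate $D_{qc}(Y)$, so the comparison morphism is invertible. ∎

### 4.2. Rings

**Theorem 4.4.** *If $\Lambda$ is a semiprime right noetherian algebra, then $\operatorname{per}\Lambda$ and $D^b(\operatorname{mod}\Lambda)$ have the realisation property.*

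*Proof.* By Goldie's theorem, $\Lambda$ has a semisimple classical right ring of fractions $Q$. Let $\mathcal T$ be the kernel of $-\otimes_\Lambda Q$. Then $\operatorname{mod}\Lambda/\mathcal T\simeq\operatorname{mod}Q$, and free modules are torsion-free. Apply Theorem 4.1. ∎

In particular, if $\Lambda$ is also flat over $k$, every exact equivalence $\operatorname{per}\Lambda\to\operatorname{per}\Gamma$ is a derived tensor product with a complex of bimodules.

## 5. The non-reduced case

In this section $\Lambda$ is an $S$-order, $D=D^b(\operatorname{mod}\Lambda)$ and $\widehat K=\widehat S\otimes_SK$. The category with the objects of $D$ and the $K$-morphisms between them is equivalent to $D^b(\operatorname{mod}\Lambda_K)$.

Since $\widehat S/S=V=\widehat K/K$ is flat over $S$, we have the following rationality test.

$(\ast)$ *An $\widehat S$-morphism is an ordinary morphism if and only if the induced $\widehat K$-morphism is a $K$-morphism.*

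### 5.1. Twisting by central ghosts

**Proposition 5.1.** *Let $z$ be a non-zero central ghost of $\Lambda_K$, and let $a\in\widehat S\smallsetminus S$. There is an $S$-linear exact autoequivalence $G$ of $D$ with the following properties:*

1. *$G$ fixes every object and is the identity on $\operatorname{mod}\Lambda$.*
2. *The restriction of $G$ to $\operatorname{per}\Lambda$ is not isomorphic to a realisable functor, even as a plain functor.*

*Proof.* **Construction.** Each $z_X$ is nilpotent, by induction on the length of $X$. The elements $p(z_X)$, for $p\in tS[t]$, therefore form a finitely generated $S$-module. Choose $0\neq f_X\in S$ such that each $f_X\,p(z_X)$ is the image of a nilpotent element of $\operatorname{End}(X)$. For this, clear denominators and then multiply by a non-zero element that kills the torsion of $\operatorname{End}(X)$.

Write $a=a_X+f_Xb_X$ with $a_X\in S$ and $b_X\in\widehat S$. Put $h_X=(1+a_Xz_X)^{-1}$. Let $e_X\in\operatorname{End}(X)$ be a nilpotent lift of $f_Xz_Xh_X$, with $e_X=0$ if $z_X=0$. Then
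$$g_X=1+b_Xe_X$$
is an invertible $\widehat S$-morphism. Over $\widehat K$ it satisfies
$$g_X=h_X(1+az_X).\tag{5.1}$$

For $u\colon X\to Y$, define
$$GX=X,\qquad Gu=g_Y\,u\,g_X^{-1}.$$
Since $1+az$ is natural, $Gu$ equals $h_Yuh_X^{-1}$ over $\widehat K$. By $(\ast)$, it is an ordinary morphism. The same argument applies to $g_Y^{-1}ug_X$, so $G$ is an $S$-linear automorphism of $D$. It satisfies (1).

Since $z$ commutes with the shift, $(\ast)$ also shows that $\xi_X=g_X[1]\,g_{X[1]}^{-1}$ is an ordinary isomorphism. This defines a natural isomorphism $G(X[1])\to(GX)[1]$.

**Exactness.** Let $X\xrightarrow uY\xrightarrow vZ\xrightarrow wX[1]$ be an exact triangle. Complete $Gu$ to an exact triangle
$$X\xrightarrow{Gu}Y\xrightarrow{v'}Z'\xrightarrow{w'}X[1].$$
By TR3 with coefficients, $(g_X,g_Y)$ extends to a morphism from the first triangle to the second. Let $s$ be its third component. Then $t=sg_Z^{-1}$ solves
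$$t\circ Gv=v',\qquad w'\circ t=\xi_X\circ Gw.$$
These are inhomogeneous $S$-linear equations in $t$. By faithful flatness they have an ordinary solution $t\colon Z\to Z'$.

Over $\widehat S$, the triangle $(Gu,Gv,\xi_XGw)$ is isomorphic to $(u,v,w)$. By faithful flatness it therefore induces long exact Hom sequences. The five lemma shows that $t$ is invertible, so this triangle is exact.

**Non-realisability.** A quasi-functor on $\operatorname{per}\Lambda$ is determined by its restriction to the object $\Lambda$ and its endomorphisms. If (2) failed, then (1) and Lemma 2.1 would give a natural isomorphism $\varphi\colon\mathrm{id}\to G$ on $\operatorname{per}\Lambda$.

The $\widehat S$-morphisms $\theta_X=g_X^{-1}\varphi_X$ would then form a natural automorphism of the identity. Since $g_{\Lambda[i]}=1$, it acts on $\Lambda[i]$ by a central unit $c_i$ of $\Lambda$. Naturality with respect to
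$$\Lambda[i]\to(\Lambda/f\Lambda)[i]\to\Lambda[i+1]$$
gives $c_{i+1}-c_i\in f\Lambda$ for every $f\ne0$. Thus all $c_i$ equal one element $c$.

By Proposition 3.7(2), applied to the identity functor, $\theta$ is multiplication by $c$. Consequently $g_X=c^{-1}\varphi_X$ is an ordinary morphism for every perfect $X$. Since $a\notin K$, equation (5.1) forces $z_X=0$.

For any $M\in D$, a sufficiently accurate perfect approximation $P\to M$ induces a bijection $\operatorname{End}(M)\to\operatorname{Hom}(P,M)$. Hence $z_P=0$ implies $z_M=0$. This contradicts $z\neq0$. ∎

### 5.2. The realisation criterion

**Theorem 5.2.** *For an $S$-order $\Lambda$, the following are equivalent:*

1. *$D^b(\operatorname{mod}\Lambda)$ has the realisation property.*
2. *$\operatorname{per}\Lambda$ has the realisation property.*
3. *Every $S$-linear exact autoequivalence of $\operatorname{per}\Lambda$ is realisable.*
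4. *Either $S=\widehat S$, or $\Lambda_K$ has no non-zero central ghost.*

*Proof.* The implication (1)⇒(2) is Proposition 2.4, (2)⇒(3) is clear, and (3)⇒(4) is Proposition 5.1.

Assume (4). By Proposition 2.3, it suffices to prove the extension property. Given $G$ and $\iota$, let $\eta$ be the extension with coefficients in $\widehat S$ from Proposition 3.7. We must show that it consists of ordinary morphisms; it is then invertible by the five lemma. This is automatic if $S=\widehat S$, so suppose that there are no non-zero central ghosts.

Applying a $K$-linear form $\ell\colon\widehat K\to K$ to the coefficients of $\eta$ gives a natural family $\ell(\eta)$ of $K$-morphisms. It commutes with the shift and equals $\ell(1)\iota$ on modules.

Fix a form $r$ with $r(1)=1$. Then $r(\eta)$ is invertible by the five lemma. If $\ell(1)=0$, then $r(\eta)^{-1}\ell(\eta)$ is a central ghost, so $\ell(\eta)=0$. Therefore each $\eta_X$ is a $K$-morphism over $\widehat K$, and $(\ast)$ finishes the proof. ∎

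Central ghosts can be obtained from Auslander–Reiten theory. The following construction is known; compare [Lin09, KY11].

**Lemma 5.3.** *A finite-dimensional symmetric $K$-algebra $B$ has a non-zero central ghost if and only if it is not semisimple.*

*Proof.* Over a semisimple algebra every complex is a sum of shifted modules, so central ghosts vanish.

Otherwise, choose a non-zero non-invertible morphism between indecomposable projective modules. It is neither injective nor surjective. Its cone $E$ is indecomposable and is not a shifted module.

Since $B$ is symmetric and $E$ is perfect, Serre duality [Hap88] gives a symmetric linear form $\operatorname{tr}$ on $\operatorname{End}(E)$ such that
$$\operatorname{Hom}(M,E)\times\operatorname{Hom}(E,M)\to K,\qquad(u,v)\mapsto\operatorname{tr}(uv),$$
is a perfect pairing for every $M\in D^b(\operatorname{mod}B)$.

Choose a non-zero symmetric linear form $\tau$ on $\operatorname{End}(E)$ that kills the radical, using the reduced trace of the residue division algebra. Define $\omega\ne0$ by $\operatorname{tr}(\omega\,\cdot)=\tau$. Then $\omega$ is central in $\operatorname{End}(E)$. By the pairing, it annihilates every non-isomorphism, in either direction, between $E$ and an indecomposable object.

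Set $z_{E[i]}=\omega[i]$, and set $z=0$ on all other indecomposable objects. By the Krull–Schmidt property, this defines a central ghost. ∎

**Corollary 5.4.** *If $S$ is complete local, the conditions of Theorem 5.2 hold for every $S$-order. For arbitrary $S$ and symmetric $\Lambda_K$, they hold if and only if $S=\widehat S$ or $\Lambda_K$ is semisimple.*

*Proof.* A complete noetherian local ring is linearly compact, so $S=\widehat S$ in the first case. The second case is Lemma 5.3. ∎

### 5.3. Gorenstein affine schemes

The dependence on cardinality in the next lemma is a phenomenon due to Gruson [Gru73]. We include a direct proof.

**Lemma 5.5.** *Let $k$ be a field and $S=k[x_1,\dots,x_d]$, with $d\geq1$. Then $S=\widehat S$ if and only if $d\ge2$ and $k$ is uncountable.*

*Proof.* If $d=1$, then $\widehat S$ is the product of the completed local rings at all closed points, so it is not a domain. If $k$ is countable, then $S$ is countable. In that case $\widehat S$ is the limit of a sequence of non-injective surjections, so it is uncountable.

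Now let $d\ge2$ and let $k$ be uncountable. Write $x=x_1$ and $y=x_2$, and take $a\in\widehat S$. It restricts to polynomials on the hyperplanes $x=c$ and $y=c'$, and these agree on the intersections.

By uncountability, there are an integer $N$ and an infinite set $C\subset k$ such that $a|_{x=c}$ has degree at most $N$ in $y$ for $c\in C$. Interpolation gives $g\in S$, of degree at most $N$ in $y$, that agrees with $a$ on $N+1$ hyperplanes $y=c'$. Then $g$ agrees with $a$ on $x=c$ for every $c\in C$. After subtracting $g$, we may assume that $a$ vanishes on these hyperplanes.

Suppose that $f\ne0$ has no non-constant factor in $k[x]$. Then $S/f$ is torsion-free over $k[x]$. By generic freeness, it becomes free after inverting one non-zero polynomial in $x$. The class of $a$ in $S/f$ is divisible by $x-c$ for infinitely many $c$, so it vanishes.

In particular, $a$ vanishes on every hyperplane $y=c'$. Exchanging the variables shows that $a\equiv0\pmod f$ for all non-zero $f\in k[x]$. Every non-zero polynomial is a product of coprime polynomials of these two kinds. Hence $a=0$. ∎

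**Theorem 5.6.** *Let $X$ be a Gorenstein affine scheme of finite type and pure dimension $d\ge1$ over a field $k$. The following are equivalent:*

1. *$\operatorname{Perf}X$ and $D^b(\operatorname{coh}X)$ have the realisation property.*
2. *Every exact autoequivalence of $\operatorname{Perf}X$ is a Fourier–Mukai functor.*
3. *Every exact autoequivalence of $D^b(\operatorname{coh}X)$ is a Fourier–Mukai functor.*
4. *$X$ is reduced, or $d\ge2$ and $k$ is uncountable.*

*Proof.* Write $X=\operatorname{Spec}\Lambda$, and choose a Noether normalisation $S=k[x_1,\dots,x_d]\subset\Lambda$. Since $\Lambda$ is Cohen–Macaulay of pure dimension $d$, it is an $S$-order. The algebra $\Lambda_K$ is commutative and Gorenstein, hence symmetric. It is semisimple exactly when $X$ is reduced.

If (4) holds, Corollary 5.4 and Lemma 5.5 give (1). The proof of Corollary 4.3 shows that (1) implies (2) and (3).

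If (4) fails, Lemmas 5.3 and 5.5 supply the input for Proposition 5.1. The resulting autoequivalence contradicts (3), and its restriction to $\operatorname{Perf}X$ contradicts (2). ∎
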